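\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\wh}{\widehat}

\title{Uniqueness and nondegeneracy of ground states\\
of $\Ds u+u=u^p$ on the line\\ when $1<s\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $s\in(1,2]$ and every integer $p\ge2$, the ground state of $\Ds u+u=u^p$ in $\R$ is unique up to symmetries and nondegenerate. The result holds for every coercive symbol which is an operator convex function of $\xi^2$. In particular it covers the ground state solitary waves of the Kawahara, Benjamin and Ostrovsky equations, for all speeds at which the symbol is positive.
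\end{abstract}

\section{Introduction}

This paper is concerned with the uniqueness and the nondegeneracy of ground states of
\begin{equation}\label{frac}
\Ds u+u=u^p
\end{equation}
when the order of the operator exceeds that of the Laplacian. For $s\le1$ both properties are known, and their proofs rest on the maximum principle and on the positivity and monotonicity of the solution. For $s>1$ the maximum principle fails and ground states may oscillate. We know of no nonperturbative uniqueness result for \eqref{frac} in this regime, even on the line and even for $s=2$.

We solve the one-dimensional problem for $1<s\le2$ and all integer powers. The proof combines a positivity property in Fourier space with a reflection inequality in physical space, and it applies to a class of operators that contains several classical water wave models.

We begin with the setting. Functions of $x\in\R$ are real valued, and the Fourier transform is normalized by $u(x)=\int\wh u(\xi)e^{ix\xi}\,d\xi$, so that $\wh{uv}=\wh u*\wh v$. A symbol $m$ is called \emph{admissible} if, for $\xi\neq0$,
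\begin{equation}\label{rep}
m(\xi)=\alpha+\beta\xi^2+\gamma\xi^4+\int_{[0,\infty)}\frac{(\xi^2-1)^2}{\xi^2+\lambda}\,d\mu(\lambda),
\end{equation}
where $\alpha,\beta\in\R$, $\gamma\ge0$ and $\mu$ is a nonnegative measure with $\int(1+\lambda)^{-1}d\mu<\infty$, and if
\begin{equation}\label{coer}
m(\xi)\ge\kappa(1+\xi^2)\qquad\text{for some }\kappa\in(0,1].
\end{equation}
Formula \eqref{rep} says exactly that $m$ is an operator convex function of $\xi^2\in(0,\infty)$ (see \cite{FHR}; only the formula will be used). Such a symbol is smooth for $\xi\ne0$, convex in $\xi^2$, and bounded by $C(\xi^{-2}+\xi^4)$.

Let $M$ be the self-adjoint operator on $L^2(\R)$ with symbol $m$. Its domain is contained in $H^2(\R)$, and its form domain is
$$
X_m:=\Big\{u\in L^2(\R):\ \|u\|_m^2:=2\pi\int m\,|\wh u|^2\,d\xi<\infty\Big\}\subset H^1(\R).
$$
Throughout the paper $p\ge2$ is an integer, and we study
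\begin{equation}\label{eq}
Mu=u^p,\qquad u\in X_m .
\end{equation}
Consider the minimization problem
\begin{equation}\label{nu}
\nu:=\inf\Big\{\|u\|_m^2:\ u\in X_m,\ \int_\R u^{p+1}\,dx=1\Big\}.
\end{equation}
If $v$ is a minimizer, then $\nu^{1/(p-1)}v$ solves \eqref{eq}. The solutions obtained in this way are the \emph{ground states}. A nonzero solution with $\wh u\ge0$ is called \emph{positive definite}. The linearized operator at a solution $u$ is
$$
L_u:=M-pu^{p-1},
$$
and translation invariance gives $L_uu'=0$.

Our first result says that there is no other degeneracy.

\begin{Theorem}\label{th:nd}
Let $m$ be admissible and let $u$ be a ground state or a positive definite solution of \eqref{eq}. Then $L_u$ has exactly one negative eigenvalue, counted with multiplicity, and
$$\operatorname{Ker}L_u=\operatorname{span}\{u'\}.$$
\end{Theorem}

The second result is uniqueness.

\begin{Theorem}\label{th:un}
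Let $m$ be admissible. Then \eqref{eq} has exactly one positive definite solution $U$. The ground states are the translates of $U$ and, if $p$ is odd, those of $-U$.
\end{Theorem}

To produce examples we use the identity
$$
t^s=1+s(t-1)-\frac{\sin\pi s}{\pi}\int_0^\infty\frac{(t-1)^2}{t+\lambda}\,\frac{\lambda^s\,d\lambda}{(1+\lambda)^2},\qquad t>0,\quad -1<s<2 .
$$
For $-1<s<0$ it is Taylor's formula at $t=1$ applied to the Stieltjes representation of $t^s$, and it extends by analyticity in $s$. It shows that $|\xi|^{2s}$ for $1\le s\le2$, and $-|\xi|^{2s}$ for $0<s\le1$, have the form \eqref{rep}. So does $\xi^{-2}=2-\xi^2+(\xi^2-1)^2/\xi^2$. This gives the following statement.

\begin{Corollary}\label{cor:ex}
For every integer $p\ge2$, Theorems \ref{th:nd} and \ref{th:un} apply to the symbols
\begin{itemize}
\item[(a)] $1+|\xi|^{2s}$ with $1\le s\le2$, that is, to \eqref{frac} in $\R$;
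\item[(b)] $\xi^4-P\xi^2+1$ with $P<2$ (Kawahara and fourth order Schr\"odinger equations);
\item[(c)] $\xi^2-2b|\xi|+1$ with $0\le b<1$ (Benjamin equation);
\item[(d)] $\xi^2+c+\xi^{-2}$ with $c>-2$ (Ostrovsky equation).
\end{itemize}
\end{Corollary}

In case (b), Theorem \ref{th:nd} means that the ground state of $u''''+Pu''+u=u^p$ is a homoclinic orbit which is transverse in its energy level, for every $P<2$.

In applications the symbol is $m+c$, where $c$ is a speed or a frequency. It is admissible for every $c>-\inf m$, and we denote by $U_c$ the corresponding solution in Theorem \ref{th:un}. The ground states then form a single curve without turning points. This curve also contains the waves obtained by minimizing the energy at fixed mass.

\begin{Corollary}\label{cor:curve}
Let $m$ be admissible. The map $c\mapsto U_c\in H^1(\R)$ is real analytic on $(-\inf m,\infty)$. Every minimizer of $\frac12\|u\|_m^2-\frac1{p+1}\int u^{p+1}$ under a constraint $\|u\|_{L^2}=\rho>0$ coincides, up to translation and sign, with some $U_c$.
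\end{Corollary}

For $s=1$, uniqueness for \eqref{frac} in $\R^N$ is due to Kwong \cite{K}. For $s<1$, the Benjamin--Ono equation was treated by Amick and Toland \cite{AT1}, and the case of $s$ close to $1$ by Fall and Valdinoci \cite{FV}. Uniqueness and nondegeneracy of ground states for all $s\in(0,1)$ were proved by Frank and Lenzmann \cite{FL} on the line, and by Frank, Lenzmann and Silvestre \cite{FLS} in every dimension. See \cite{FW,JZZ,SZZ} for recent results on positive solutions.

Without a maximum principle much less is available. In case (b), uniqueness and nondegeneracy are known for $P\le-2$, when the operator is a product of two positive second order operators \cite{AT2,BCT,BCSN}. As soon as $P$ crosses $-2$ there are infinitely many homoclinic solutions \cite{BCT}, so that some restriction on the solutions is necessary in Theorem \ref{th:un}. Albert \cite{A} derived the conclusion of Theorem \ref{th:nd} from a total positivity condition on the Fourier transform, which can be checked for explicit solutions. For the Kawahara, Benjamin and Ostrovsky equations, the other results known to us concern limiting regimes or restricted ranges of speeds \cite{KM,ABR,ADM,ZL}. Elsewhere nondegeneracy is taken as a hypothesis, as in \cite{PA}.

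Several of our tools have a history. The use of $|\wh u|$ to identify minimizers comes from \cite{BL,LS,BLS}. The sum of squares in Lemma \ref{odd} is modelled on linearized collision operators in kinetic theory (compare \cite{CCL}). For pure powers of the Laplacian, inequalities closely related to Lemma \ref{refl} appear in \cite{LM,MN}. Deducing uniqueness from nondegeneracy by continuation is the strategy of \cite{FL}. The new point is that Lemmas \ref{refl} and \ref{odd} together control the linearized operator on even functions, with no information on the shape of the solution or on the zeros of the eigenfunctions.

We do not treat noninteger $p$, orders $s>2$, or dimensions $N\ge2$. The first restriction comes from the arguments in Fourier space, and the other two from Lemma \ref{refl}.

The paper is organized as follows. Section \ref{S2} contains the basic facts on positive definite solutions and minimizers, and the reflection inequality. Theorem \ref{th:nd} is proved in Section \ref{S3}. Section \ref{S4} gives the openness and compactness properties needed for the continuation. In Section \ref{S5} we deform $m$ into $1+\xi^2$ and prove Theorem \ref{th:un} and Corollary \ref{cor:curve}.

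\section{Preliminaries}\label{S2}

\subsection{Positive definite solutions}

If $u\in H^1(\R)$, then $\wh u\in L^1\cap L^2$. The convolution of two or more such functions is bounded and continuous. We write $f^{*k}$ for the $k$-fold convolution of $f$.

A function $u\in H^1(\R)$ solves \eqref{eq} if and only if $u=M^{-1}u^p$, that is, $m\wh u=\wh u^{*p}$. In this case $u^p\in H^1$, so $u\in H^3(\R)\subset C^2(\R)$, and $u'$ belongs to the domain of $M$ and to the kernel of $L_u$. Since $u$ vanishes at infinity, the potential $pu^{p-1}$ is relatively compact with respect to $M$. Hence the spectrum of $L_u$ below $\kappa$ is discrete. The quadratic form of $L_u$ is
$$
\cQ_u(w):=\|w\|_m^2-p\int_\R u^{p-1}w^2\,dx,\qquad w\in X_m .
$$
Every nonzero solution satisfies
\begin{equation}\label{neg}
\|u\|_m^2=\int_\R u^{p+1}\,dx,\qquad \cQ_u(u)=-(p-1)\|u\|_m^2<0 .
\end{equation}
A positive definite solution is even, and
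\begin{equation}\label{top}
u(0)=\|u\|_{L^\infty},\qquad u''(0)=-\int\xi^2\,\wh u\,d\xi<0 .
\end{equation}

\begin{Lemma}\label{pos}
Let $f\in L^1\cap L^2$ be even, nonnegative and nonzero. Assume that $f>0$ a.e.\ on $\Omega:=\{f^{*p}>0\}$. Then $\Omega=\R$. In particular, if $u$ is a positive definite solution of \eqref{eq}, then $\wh u^{*p}>0$ everywhere and $\wh u>0$ a.e.
\end{Lemma}

\begin{proof}
The set $\Omega$ is open, symmetric and nonempty. By assumption, any sum of $p$ points of $\Omega$ lies in $\Omega$. So, together with an interval, $\Omega$ contains an interval $p$ times as long, and hence it contains arbitrarily long intervals $I$. Fix $\xi_*\in\Omega$. Then $I-I+(p-2)\xi_*\subset\Omega$ for all these $I$, which gives $\Omega=\R$. For a positive definite solution, the assumption follows from $m\wh u=\wh u^{*p}$.
\end{proof}

We equip the hyperplane
$$\Sigma:=\{(\xi_0,\dots,\xi_p)\in\R^{p+1}:\ \xi_0+\dots+\xi_p=0\}$$
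with the measure $d\sigma=d\xi_1\cdots d\xi_p$, which is invariant under permutations of the $p+1$ coordinates. For $v_0,\dots,v_p\in H^1(\R)$,
\begin{equation}\label{prod}
\int_\R v_0\cdots v_p\,dx=2\pi\int_\Sigma\wh v_0(\xi_0)\cdots\wh v_p(\xi_p)\,d\sigma .
\end{equation}

\subsection{Minimizers}

The two lemmas of this subsection are essentially known (see \cite{BL,LS,BLS}), and we prove them for completeness. Given $u\in X_m$, let $u^\sharp$ be the function with Fourier transform $|\wh u|$. By \eqref{prod},
\begin{equation}\label{sharp}
\|u^\sharp\|_m=\|u\|_m,\qquad\|u^\sharp\|_{L^2}=\|u\|_{L^2},\qquad\int_\R u^{p+1}\,dx\le\int_\R(u^\sharp)^{p+1}\,dx .
\end{equation}

\begin{Lemma}\label{phase}
If $u\ne0$ and both $u$ and $u^\sharp$ solve \eqref{eq}, then $u=\varepsilon u^\sharp(\cdot-x_0)$ for some $x_0\in\R$ and some $\varepsilon\in\{\pm1\}$ with $\varepsilon^{p+1}=1$.
\end{Lemma}

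\begin{proof}
Let $f=|\wh u|$. By Lemma \ref{pos}, the function $\chi:=\wh u^{*p}/f^{*p}$ is continuous on $\R$. It equals $\wh u/f$ a.e., so $|\chi|=1$ and $\chi(-\xi)=\overline{\chi(\xi)}$. By \eqref{neg}, equality holds in the last relation of \eqref{sharp}. Since $f>0$ a.e., \eqref{prod} gives
$$\chi(\xi_0)\cdots\chi(\xi_p)=1\qquad\text{on }\Sigma .$$
Thus $\varepsilon:=\chi(0)\in\{\pm1\}$ satisfies $\varepsilon^{p+1}=1$. Taking all but three coordinates equal to zero, we see that $\varepsilon\chi$ is a continuous character of $\R$. Hence $\chi(\xi)=\varepsilon e^{-ix_0\xi}$.
\end{proof}

\begin{Lemma}\label{exist}
Ground states exist. Each of them has the form $\varepsilon u(\cdot-x_0)$, where $\varepsilon^{p+1}=1$ and $u$ is a positive definite ground state.
\end{Lemma}

\begin{proof}
We have $\nu>0$ by \eqref{coer} and the Sobolev inequality, and $\nu<\infty$ by testing with a multiple of the function whose transform is $\xi^2e^{-\xi^2}$. With $q=2/(p+1)<1$, homogeneity gives $\|v\|_m^2\ge\nu(\int v^{p+1})_+^q$ for all $v\in X_m$.

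By \eqref{sharp} there is a minimizing sequence $v_n$ with $\wh v_n\ge0$. From $1\le\|v_n\|_{L^\infty}^{p-1}\|v_n\|_{L^2}^2$ we see that $v_n(0)=\|v_n\|_{L^\infty}$ is bounded away from zero. So a subsequence converges, weakly in $X_m$ and locally uniformly, to some $v\ne0$. Let $a=\int v^{p+1}$. Expanding the power, we find $\int(v_n-v)^{p+1}\to1-a$. Therefore
$$
\nu=\|v\|_m^2+\lim_{n\to\infty}\|v_n-v\|_m^2\ge\|v\|_m^2+\nu(1-a)_+^q .
$$
As $v\neq0$, this implies $a>0$. It then implies $1\ge a^q+(1-a)_+^q$, which forces $a=1$. Thus $v$ is a minimizer.

If $v$ is any minimizer, then so is $v^\sharp$, by \eqref{sharp} and homogeneity. The second assertion now follows from Lemma \ref{phase}.
\end{proof}

\subsection{A reflection inequality}

The next lemma is the only step in the proof of the two theorems that uses the structure of \eqref{rep}. For $m=1+|\xi|^{2s}$ with $s<1$, the inequality goes in the opposite direction.

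\begin{Lemma}\label{refl}
Let $m$ be admissible, let $w\in X_m$ be even with $w(0)=0$, and set $\widetilde w(x):=\sgn(x)\,w(x)$. Then $\widetilde w\in X_m$ and
$$\|\widetilde w\|_m\le\|w\|_m .$$
\end{Lemma}

\begin{proof}
For a function $a(\xi)$ write $E_a(v):=2\pi\int a\,|\wh v|^2\,d\xi$. Since $w(0)=0$, we have $\widetilde w\in H^1(\R)$, with $|\widetilde w|=|w|$ and $|\widetilde w'|=|w'|$ a.e. So
\begin{equation}\label{same}
E_a(\widetilde w)=E_a(w)\qquad\text{for }a=1\text{ and }a=\xi^2 .
\end{equation}
If $\gamma>0$, then $w\in H^2(\R)$, and $w'(0)=0$ because $w$ is even. In this case $\widetilde w\in H^2(\R)$ and \eqref{same} also holds for $a=\xi^4$.

Let $\lambda=k^2$ with $k>0$. The operator with symbol $r_\lambda:=(\xi^2+\lambda)^{-1}$ has kernel $e^{-k|x-y|}/(2k)$. The products $w(x)w(y)$ and $\widetilde w(x)\widetilde w(y)$ are equal if $xy>0$ and opposite if $xy<0$. Hence
$$
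E_{r_\lambda}(w)-E_{r_\lambda}(\widetilde w)=\frac2k\Big(\int_0^\infty e^{-kx}w(x)\,dx\Big)^2\ge0 .
$$
Now
$$
a_\lambda:=\frac{(\xi^2-1)^2}{\xi^2+\lambda}=\xi^2-2-\lambda+(1+\lambda)^2r_\lambda ,
$$
and so \eqref{same} gives $E_{a_\lambda}(\widetilde w)\le E_{a_\lambda}(w)$ for every $\lambda>0$. By monotone convergence the same is true for $\lambda=0$. We integrate with respect to $\mu$, using Tonelli's theorem, and add the polynomial part of \eqref{rep}.
\end{proof}

\section{Nondegeneracy}\label{S3}

By Lemma \ref{exist}, it suffices to prove Theorem \ref{th:nd} for positive definite solutions. In this section $u$ is such a solution and $f:=\wh u$. Since $u$ is even, $L_u$ leaves invariant the even and the odd functions, and we consider them separately.

\subsection{The linearized operator on odd functions}

\begin{Lemma}\label{odd}
For every odd $w\in X_m$ we have $\cQ_u(w)\ge0$. Equality holds only if $w$ is a multiple of $u'$.
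\end{Lemma}

\begin{proof}
By Lemma \ref{pos} we can write $\wh w=if\psi$, with $\psi$ real and odd. Consider on $\Sigma$ the finite measure
$$d\Pi:=f(\xi_0)\cdots f(\xi_p)\,d\sigma ,$$
which is invariant under permutations. By the equation, the marginal of each coordinate has density $f\,f^{*p}=mf^2$. Consequently
$$
\|w\|_m^2=2\pi\int_\Sigma\psi(\xi_0)^2\,d\Pi ,
$$
and in particular $\psi(\xi_j)\in L^2(\Pi)$ for each $j$. On the other hand, \eqref{prod} gives
$$
\int_\R u^{p-1}w^2\,dx=-2\pi\int_\Sigma\psi(\xi_0)\psi(\xi_1)\,d\Pi .
$$
Using the invariance under permutations, we obtain
\begin{equation}\label{square}
\cQ_u(w)=\frac{2\pi}{p+1}\int_\Sigma\big(\psi(\xi_0)+\dots+\psi(\xi_p)\big)^2\,d\Pi\ge0 .
\end{equation}

Suppose that $\cQ_u(w)=0$. Then $w$ minimizes $\cQ_u$ among odd functions, so $L_uw=0$. This means that $m\wh w=p\,f^{*(p-1)}*\wh w$, whence
$$\psi=\frac{p\,f^{*(p-1)}*\wh w}{i\,f^{*p}}$$
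is continuous on $\R$. The density of $\Pi$ is positive a.e., so \eqref{square} shows that $\psi(\xi_0)+\dots+\psi(\xi_p)=0$ on all of $\Sigma$. As $\psi$ is odd, taking all but three coordinates equal to zero yields $\psi(\xi+\eta)=\psi(\xi)+\psi(\eta)$. Thus $\psi(\xi)=b\xi$ for some $b\in\R$, that is, $w=bu'$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{th:nd}}

We claim that, on even functions, $L_u$ has at most one nonpositive eigenvalue, counted with multiplicity.

Otherwise there are two linearly independent even eigenfunctions with nonpositive eigenvalues. Some nontrivial linear combination $z$ of them vanishes at the origin. It satisfies $\cQ_u(z)\le0$, and $z\in H^2(\R)\subset C^1(\R)$. The function $\widetilde z=\sgn(x)z$ is odd and $\widetilde z^{\,2}=z^2$. So Lemmas \ref{odd} and \ref{refl} give
$$
0\le\cQ_u(\widetilde z)\le\cQ_u(z)\le0 .
$$
By the equality case of Lemma \ref{odd}, $z=b\sgn(x)u'$ with $b\ne0$. The one-sided derivatives of $z$ at the origin are then $\pm b\,u''(0)$, and they differ by \eqref{top}. This contradicts $z\in C^1(\R)$ and proves the claim.

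By \eqref{neg}, $L_u$ does have a negative eigenvalue on even functions. It is therefore simple, and there is no even function in the kernel other than zero. By Lemma \ref{odd}, $L_u$ is nonnegative on odd functions, with kernel spanned by $u'$. This proves Theorem \ref{th:nd}.\qed

\section{Uniqueness (preliminary observations)}\label{S4}

We fix an admissible symbol $m=m_0$ and set
$$
m_1:=1+\xi^2,\qquad m_\theta:=(1-\theta)m_0+\theta m_1,\qquad\theta\in[0,1].
$$
Each $m_\theta$ is admissible and $m_\theta\ge\kappa m_1$. We use $\|\cdot\|_{m_1}$ as the norm of $H^1(\R)$.

Let $K_\theta$ be the operator with symbol $1/m_\theta$. The operators $K_\theta:L^2\to H^1$ are uniformly bounded and, by dominated convergence, strongly continuous in $\theta\in[0,1]$. Since $|m_0-m_1|\le m_0/\kappa\le m_\theta/(\kappa(1-\theta))$, they depend smoothly on $\theta\in[0,1)$ in operator norm.

We denote by $\cP_\theta$ the set of positive definite solutions for the symbol $m_\theta$, that is,
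$$
\cP_\theta:=\{u\in H^1(\R)\setminus\{0\}:\ \wh u\ge0,\ u=K_\theta u^p\}.
$$
Theorem \ref{th:nd} applies to all of them. We first show that positive definiteness is an open condition among even solutions.

\begin{Lemma}\label{open}
Let $u$ be a positive definite solution for some admissible symbol. Let $u_n$ be even solutions for admissible symbols $m^{(n)}\ge\kappa m_1$, with $u_n\to u$ in $H^1(\R)$. Then $\wh u_n\ge0$ for $n$ large.
\end{Lemma}

\begin{proof}
The functions $f_n:=\wh u_n$ are real and converge to $f:=\wh u$ in $L^1\cap L^2$. Hence $f_n^{*p}\to f^{*p}$ uniformly. Given $R>0$, Lemma \ref{pos} shows that $f_n=f_n^{*p}/m^{(n)}\ge0$ on $[-R,R]$ for $n$ large.

A product of real numbers can be negative only if one of its factors is. So the negative parts satisfy
$$(f_n^{*p})^-\le p\,|f_n|^{*(p-1)}*f_n^-\le C\|f_n^-\|_{L^2},$$
with $C$ independent of $n$ and $R$. It follows that, for $n$ large,
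$$
\|f_n^-\|_{L^2}\le\frac C\kappa\Big(\int_{|\xi|>R}\frac{d\xi}{(1+\xi^2)^2}\Big)^{1/2}\|f_n^-\|_{L^2}.
$$
Choosing $R$ large, we conclude that $f_n^-=0$.
\end{proof}

Next, the bound on the number of negative eigenvalues prevents solutions from splitting into distant bumps.

\begin{Lemma}\label{comp}
Let $\theta_n\to\theta$ in $[0,1]$, and let $u_n\in\cP_{\theta_n}$ be bounded in $H^1(\R)$. Then a subsequence converges in $H^1(\R)$ to an element of $\cP_\theta$.
\end{Lemma}

\begin{proof}
By \eqref{neg} and \eqref{top},
$$\kappa\|u_n\|_{L^2}^2\le\int_\R u_n^{p+1}\,dx\le u_n(0)^{p-1}\|u_n\|_{L^2}^2 ,$$
so $u_n(0)^{p-1}\ge\kappa$. Up to a subsequence, $u_n$ converges weakly in $H^1$ and locally uniformly to some $u\ne0$ with $\wh u\ge0$. Since $u_n^p\rightharpoonup u^p$ in $L^2$, and the self-adjoint operators $K_{\theta_n}$ converge strongly, we have $u=K_\theta u^p$. Thus $u\in\cP_\theta$.

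We claim that $u_n\to u$ uniformly. If not, along a subsequence there are points $x_n$ with $|x_n|\to\infty$ such that $u_n(\cdot+x_n)$ converges, weakly in $H^1$ and locally uniformly, to some $v\ne0$. As above, $v=K_\theta v^p$. Functions with Fourier transform in $C^\infty_c(\R\setminus\{0\})$ are dense in $X_{m_\theta}$. So, by \eqref{neg}, there are two such functions $\varphi_1,\varphi_2$ with $\cQ_u(\varphi_1)<0$ and $\cQ_v(\varphi_2)<0$, where the forms refer to $m_\theta$.

Consider the matrix of $\cQ_{u_n}$, for the symbol $m_{\theta_n}$, on the pair $\varphi_1$, $\varphi_2(\cdot-x_n)$. Its diagonal entries converge to $\cQ_u(\varphi_1)$ and $\cQ_v(\varphi_2)$. Its off-diagonal entry tends to zero, by the Riemann--Lebesgue lemma and because $\int|\varphi_1|\,|\varphi_2(\cdot-x_n)|\to0$. Hence $L_{u_n}$ has at least two negative eigenvalues for $n$ large. This contradicts Theorem \ref{th:nd} and proves the claim.

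Finally, since $p\ge2$,
$$\|u_n^p-u^p\|_{L^2}\le C\|u_n-u\|_{L^\infty}\big(\|u_n\|_{L^2}+\|u\|_{L^2}\big)\to0 .$$
Therefore $u_n=K_{\theta_n}u_n^p\to K_\theta u^p=u$ in $H^1(\R)$.
\end{proof}

\section{Uniqueness (construction of branches and completion of the proof)}\label{S5}

\subsection{Construction of branches}

A \emph{branch} on an interval $I\subset[0,1]$ is a continuous map $I\ni\theta\mapsto u_\theta\in H^1(\R)$ such that $u_\theta\in\cP_\theta$ for all $\theta\in I$. We denote by $H^1_e$ the space of even functions in $H^1(\R)$.

\begin{Lemma}\label{local}
Let $\theta_*\in[0,1]$ and $u_*\in\cP_{\theta_*}$. There are an interval $I\ni\theta_*$, relatively open in $[0,1]$, a neighborhood $\mathcal N$ of $u_*$ in $H^1_e$, and a branch $u_\theta$ on $I$ such that $\cP_\theta\cap\mathcal N=\{u_\theta\}$ for all $\theta\in I$. The branch is of class $C^1$ on $I\setminus\{1\}$.
\end{Lemma}

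\begin{proof}
Define $F:[0,1]\times H^1_e\to H^1_e$ by $F(\theta,u):=u-K_\theta u^p$. This map is continuous, and
$$\partial_uF(\theta,u)\,w=w-pK_\theta(u^{p-1}w).$$
Multiplication by $u^{p-1}$ is compact from $H^1$ to $L^2$ and depends continuously on $u$. Since $K_\theta$ is strongly continuous, $\partial_uF$ is continuous in operator norm, and it is a compact perturbation of the identity. At $(\theta_*,u_*)$ its kernel consists of even elements of $\operatorname{Ker}L_{u_*}$, so it is trivial by Theorem \ref{th:nd}.

The implicit function theorem now gives a locally unique continuous curve of zeros of $F$ through $(\theta_*,u_*)$. The curve is $C^1$ for $\theta<1$, because $F$ is. By Lemma \ref{open}, its points are positive definite if $I$ is small enough.
\end{proof}

By Lemma \ref{local}, the set on which two branches agree is open, and it is clearly closed. Thus
\begin{equation}\label{agree}
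\text{two branches on the same interval that agree at one point coincide.}
\end{equation}

\begin{Proposition}\label{global}
Every element of $\cP_0$ is the initial point of a branch on $[0,1]$.
\end{Proposition}

\begin{proof}
Let $\theta_*$ be the supremum of the numbers $\tau$ such that there is a branch on $[0,\tau]$ with the given initial point. By Lemma \ref{local} and \eqref{agree}, $\theta_*>0$ and there is a $C^1$ branch $u_\theta$ on $[0,\theta_*)$. Set
$$
S(\theta):=\int_\R u_\theta^{p+1}\,dx=\int_\R u_\theta^p\,K_\theta u_\theta^p\,dx=\|u_\theta\|_{m_\theta}^2\ge\kappa\|u_\theta\|_{H^1}^2 .
$$
We differentiate the second integral. Using $K_\theta u_\theta^p=u_\theta$ and $\partial_\theta(1/m_\theta)=(m_0-m_1)/m_\theta^2$, we get
$$
S'=2\pi\int(m_0-m_1)\,|\wh u_\theta|^2\,d\xi+2p\int_\R u_\theta^p\,\partial_\theta u_\theta\,dx .
$$
The last term equals $\frac{2p}{p+1}S'$. Hence
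$$
\frac{p-1}{p+1}\,S'=2\pi\int(m_1-m_0)\,|\wh u_\theta|^2\,d\xi\le\|u_\theta\|_{H^1}^2\le\frac S\kappa .
$$
By Gronwall's inequality, $u_\theta$ is bounded in $H^1(\R)$ on $[0,\theta_*)$.

By Lemma \ref{comp}, there are $\theta_n\nearrow\theta_*$ such that $u_{\theta_n}$ converges in $H^1(\R)$ to some $u_*\in\cP_{\theta_*}$. Consider the local branch through $u_*$ given by Lemma \ref{local}, defined on an interval $I$. It agrees with $u_\theta$ at $\theta_n$ for $n$ large, and therefore on $I\cap[0,\theta_*)$, by \eqref{agree}. So our branch extends to $[0,\theta_*]\cup I$. By the definition of $\theta_*$, this is possible only if $\theta_*=1$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{th:un}}

An element $u$ of $\cP_1$ is an even, decaying solution of $-u''+u=u^p$ with $u(0)>0$. Then $u'(0)=0$, and the identity $(u')^2=u^2-\frac2{p+1}u^{p+1}$ gives $u(0)^{p-1}=(p+1)/2$. By uniqueness for the Cauchy problem, $\cP_1$ has at most one element.

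Given two elements of $\cP_0$, the branches provided by Proposition \ref{global} therefore agree at $\theta=1$. By \eqref{agree} they agree at $\theta=0$. So $\cP_0$ has at most one element. By Lemma \ref{exist} it has exactly one, $U$, which is a ground state, and every ground state has the form $\varepsilon U(\cdot-x_0)$ with $\varepsilon^{p+1}=1$. Conversely, all these functions are ground states, by the symmetries of \eqref{nu}.\qed

\subsection{Proof of Corollary \ref{cor:curve}}

The map $(c,u)\mapsto u-(M+c)^{-1}u^p$ is real analytic on $(-\inf m,\infty)\times H^1_e$. As in Lemma \ref{local}, its derivative in $u$ is invertible at each point $(c,U_c)$. The analytic implicit function theorem gives an analytic curve of even solutions through that point. Near the point they are positive definite, by Lemma \ref{open}. So they coincide with the solutions $U_c$, by Theorem \ref{th:un}.

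Now let $u$ minimize the energy at fixed $L^2$ norm. By \eqref{sharp}, $u^\sharp$ is also a minimizer and $\int u^{p+1}=\int(u^\sharp)^{p+1}$. Both functions solve an equation $(M+c)v=v^p$, and testing each equation with its solution shows that the multiplier $c$ is the same. Thus $f:=|\wh u|$ satisfies $(m+c)f=f^{*p}$. Lemma \ref{pos} gives $f^{*p}>0$ everywhere. It follows that $m+c>0$ a.e., and that $1/(m+c)=f/f^{*p}$ belongs to $L^2_{loc}(\R)$.

Suppose that $\inf(m+c)=0$. By \eqref{coer}, the infimum is either attained at some $\xi_*\ne0$ or approached as $\xi\to0$. In the first case $m+c\le C|\xi-\xi_*|$ near $\xi_*$, by smoothness. In the second case $m+c\le C\xi^2$ near the origin, by convexity in $\xi^2$. Both contradict $1/(m+c)\in L^2_{loc}(\R)$.

Hence $c>-\inf m$, and $u^\sharp=U_c$ by Theorem \ref{th:un}. Lemma \ref{phase}, applied to the symbol $m+c$, shows that $u$ is a translate of $\pm U_c$.\qed

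\begin{thebibliography}{99}

\bibitem{ADM} M. Abdallah, M. Darwich and L. Molinet, \emph{On the uniqueness and orbital stability of slow and fast solitary wave solutions of the Benjamin equation}, preprint (2024).

\bibitem{A} J. P. Albert, \emph{Positivity properties and stability of solitary-wave solutions of model equations for long waves}, Comm. Partial Differential Equations 17 (1992).

\bibitem{ABR} J. P. Albert, J. L. Bona and J. M. Restrepo, \emph{Solitary-wave solutions of the Benjamin equation}, SIAM J. Appl. Math. 59 (1999).

\bibitem{AT1} C. J. Amick and J. F. Toland, \emph{Uniqueness and related analytic properties for the Benjamin--Ono equation: a nonlinear Neumann problem in the plane}, Acta Math. 167 (1991).

\bibitem{AT2} C. J. Amick and J. F. Toland, \emph{Homoclinic orbits in the dynamic phase-space analogy of an elastic strut}, European J. Appl. Math. 3 (1992).

\bibitem{BCSN} D. Bonheure, J.-B. Casteras, E. Moreira dos Santos and R. Nascimento, \emph{Orbitally stable standing waves of a mixed dispersion nonlinear Schr\"odinger equation}, SIAM J. Math. Anal. 50 (2018).

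\bibitem{BL} T. Boulenger and E. Lenzmann, \emph{Blowup for biharmonic NLS}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{BCT} B. Buffoni, A. R. Champneys and J. F. Toland, \emph{Bifurcation and coalescence of a plethora of homoclinic orbits for a Hamiltonian system}, J. Dynam. Differential Equations 8 (1996).

\bibitem{BLS} L. Bugiera, E. Lenzmann and J. Sok, \emph{On symmetry and uniqueness of ground states for linear and nonlinear elliptic PDEs}, preprint (2019).

\bibitem{CCL} E. A. Carlen, M. C. Carvalho and M. Loss, \emph{Determination of the spectral gap for Kac's master equation and related stochastic evolution}, Acta Math. 191 (2003).

\bibitem{FV} M. M. Fall and E. Valdinoci, \emph{Uniqueness and nondegeneracy of positive solutions of $(-\Delta)^su+u=u^p$ in $\R^N$ when $s$ is close to $1$}, Comm. Math. Phys. 329 (2014).

\bibitem{FW} M. M. Fall and T. Weth, \emph{Nondegeneracy properties and uniqueness of positive solutions to a class of fractional semilinear equations}, arXiv:2310.10577.

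\bibitem{FL} R. L. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013).

\bibitem{FLS} R. L. Frank, E. Lenzmann and L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016).

\bibitem{FHR} U. Franz, F. Hiai and \'E. Ricard, \emph{Higher order extension of L\"owner's theory: operator $k$-tone functions}, Trans. Amer. Math. Soc. 366 (2014).

\bibitem{JZZ} Y. Jiang, X. Zeng and H. S. Zhou, \emph{Uniqueness and nondegeneracy of positive solutions for a class of fractional Schr\"odinger equations in $\R$}, arXiv:2611.20376.

\bibitem{KM} A. Kabakouala and L. Molinet, \emph{On the stability of the solitary waves to the (generalized) Kawahara equation}, J. Math. Anal. Appl. 457 (2018).

\bibitem{K} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989).

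\bibitem{LS} E. Lenzmann and J. Sok, \emph{A sharp rearrangement principle in Fourier space and symmetry results for PDEs with arbitrary order}, Int. Math. Res. Not. (2021).

\bibitem{LM} O. Lopes and M. Mari\c s, \emph{Symmetry of minimizers for some nonlocal variational problems}, J. Funct. Anal. 254 (2008).

\bibitem{MN} R. Musina and A. I. Nazarov, \emph{On fractional Laplacians -- II}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016).

\bibitem{PA} R. Parker and A. Aceves, \emph{Multi-pulse solitary waves in a fourth-order nonlinear Schr\"odinger equation}, Phys. D 422 (2021).

\bibitem{SZZ} X. Su, C. Zhang and J. Zhang, \emph{Uniqueness of positive solutions of mixed Laplacian and fractional Laplacian in $\R$}, arXiv:2611.12035.

\bibitem{ZL} P. Zhang and Y. Liu, \emph{Symmetry and uniqueness of the solitary-wave solution for the Ostrovsky equation}, Arch. Ration. Mech. Anal. 196 (2010).

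\end{thebibliography}

\end{document}
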